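\documentclass[smallextended,numbook,runningheads]{svjour3}
\usepackage{amsmath,amssymb}
\smartqed
\journalname{}
\def\R{\mathbb{R}}
\def\iu{\mathrm{i}}
\def\e{\mathrm{e}}
\def\d{\mathrm{d}}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\cA{\mathcal{A}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}

\title{Failure of the $t^{-1/2}$ decay law for the complex defocusing cubic Klein--Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Slow decay for the defocusing cubic Klein--Gordon equation}
\institute{}
\maketitle

\begin{abstract}
We study complex-valued solutions of the defocusing cubic Klein--Gordon equation on the line. Small localized solutions are known to decay like $t^{-1/2}$ and to approach a sum of two polarized waves with bounded envelopes. We prove that both statements are false for general localized data. For every $p$ there is a solution with Schwartz initial data and arbitrarily small energy whose amplitude exceeds $t^{-1/2}(\log t)^p$ at all large times. The cause is a modulational instability between the two polarizations. It turns exponentially small perturbations into ripples that compress the wave, and it can be triggered infinitely often. Each ripple is described by a modulated Fourier expansion. Its defect is removed by a stability estimate that holds in spite of the instability, because it leaves the initial data free.
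\end{abstract}

\section{Introduction}

\subsection{Problem formulation}
The subject of this paper is the equation
\begin{equation}\label{eq:KGeps}
\eps^2\partial_t^2u-\partial_x^2u+\frac1{\eps^2}u+\lambda|u|^2u=0,\qquad x\in\R,\ t\ge0,
\end{equation}
for complex-valued $u$, in the defocusing case $\lambda>0$. Shi and Lubich \cite{SL} approximate its wave packets by the sum of two polarized waves with nonlinear Schr\"odinger envelopes, and they base their numerical methods on this decomposition. In their setting $\eps$ is small, the time interval is bounded, and the two waves quickly separate.

We ask whether such a description eventually becomes valid for \emph{every} smooth localized solution. This is plausible: the energy is positive, dispersion separates different velocities, and $1/t$ supplies a small parameter. The value of $\eps$ plays no role in the question, since $\eps\sqrt\lambda\,u(\eps^2t,\eps x)$ solves
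\begin{equation}\label{eq:KG}
\partial_t^2u-\partial_x^2u+u+|u|^2u=0 .
\end{equation}
With $t=\rho\cosh y$ and $x=\rho\sinh y$, the expected behaviour, called modified scattering, is
\begin{equation}\label{eq:ms}
u=\rho^{-1/2}\sum_\pm a^\pm(y)\,\e^{\mp\iu(\rho+\phi^\pm(y)\log\rho)}+o(\rho^{-1/2})
\end{equation}
with bounded envelopes $a^\pm$ and real functions $\phi^\pm$. It implies the decay rate $t^{-1/2}$ of the linear equation along each ray.

The answer is negative. Theorem~\ref{thm:main} gives solutions of \eqref{eq:KG} with Schwartz data whose amplitude along a ray is at least $t^{-1/2}(\log t)^p$, for any prescribed $p$.

\subsection{Related literature}
For small real data, \eqref{eq:ms} is due to Delort \cite{Delort}; see also \cite{LS1,HN}. For small complex data, the decay was proved by Sunagawa \cite{Sunagawa} and the asymptotic formula by Segata \cite{Segata}. Smallness is measured there in norms that control spatial localization.

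Several results suggest that smallness is unnecessary for defocusing equations. Lindblad and Soffer \cite{LS2} construct real solutions of \eqref{eq:KG} with prescribed envelopes of any size, and Kawamoto and Mizutani \cite{KM} do so for Schr\"odinger equations. Deift and Zhou prove modified scattering for all localized solutions of the integrable defocusing cubic Schr\"odinger equation \cite{DZ1} and treat small perturbations of that equation in \cite{DZ2}.

The negative results known to us are of two kinds. The first uses data with slow spatial decay \cite{Chen}. The second concerns special cubic systems for which already the limiting ordinary differential equation has growing solutions; see \cite{MSU} and the references there. In our example the data decay rapidly, the energy is coercive, and the limiting ordinary differential equation preserves both amplitudes. We know of no earlier example of this type.

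\subsection{Amplification by ripples}
Where the two polarized waves overlap, their envelopes obey the coupled Schr\"odinger system of the nonrelativistic limit \cite{MN}. The cross-coupling is twice the self-coupling, which makes a balanced mixture unstable. This is a known form of parametric resonance \cite{GKLS}. Linearization about such a state is analogous to that in \cite{BV}: as the wave spreads, each frequency is amplified by a finite factor, exponentially large in the squared envelope $\mu$.

We show that a suitably shaped ripple, produced by this instability, raises $\mu$ by a fixed factor at a point where the mixture is again balanced. A much finer ripple can then be placed at that point. Since $\mu$ increases geometrically, the perturbations needed to trigger the ripples become small so fast that their sum is a Schwartz function.

The obstacle is that the instability also amplifies every error, far beyond what a Gronwall argument can absorb. We therefore correct defects without prescribing initial data, by a multiplier estimate and duality. This principle goes back to the work of Friedrichs \cite{Friedrichs} and Morawetz \cite{Morawetz} on equations of mixed type. Our multiplier is a second variation of the pseudo-conformal energy. We also use hyperbolic coordinates \cite{Klainerman}, analytic hydrodynamic approximations as in \cite{Gerard}, and modulated Fourier expansions \cite{HLW}. The idea of letting each layer amplify a finer one appears in the blow-up constructions of \cite{CM}.

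\subsection{Outline}
Section~\ref{sec:prep} derives the envelope equations and constructs one ripple. Section~\ref{sec:iter} sets up the iteration, and Section~\ref{sec:main}, which states the main results, reduces them to a single iteration step. The defect of that step is estimated in Section~\ref{sec:cons}. Section~\ref{sec:stab} contains the stability estimates and completes the proofs.

\subsection{Extensions}
By scaling, the results hold for \eqref{eq:KGeps} with any $\eps>0$ and $\lambda>0$. They do not conflict with the bounds of \cite{SL} on bounded time intervals. The instability is absent for real-valued solutions, about which we make no claim. We do not know whether slow decay can occur for compactly supported data, whether it is generic, or whether the logarithm can be replaced by a power of $t$.

\section{Preparation: Polarized envelopes, hydrodynamic form, and compressing ripples}\label{sec:prep}

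Throughout, $\chi$ is a smooth even function with $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Operations on pairs are componentwise, except for multiplication by
\[
G=\begin{pmatrix}1&2\\2&1\end{pmatrix}.
\]

\subsection{Polarized envelopes}
Put $\tau=\log\rho$, $s=1/\rho$ and $w=\rho^{1/2}u$. Inside the light cone, \eqref{eq:KG} reads
\begin{equation}\label{eq:w}
\cN(w):=\rho(w_{\rho\rho}+w)-s(w_{yy}-\tfrac14w)+|w|^2w=0 .
\end{equation}
The speed of propagation in the variables $(\tau,y)$ is $1$. The \emph{envelopes} of a function $w$ are
\[
A_1=\tfrac12\e^{\iu\rho}(w+\iu w_\rho),\qquad A_2=\tfrac12\e^{\iu\rho}(\bar w+\iu\bar w_\rho).
\]
Thus $w=w_A:=A_1\e^{-\iu\rho}+\bar A_2\e^{\iu\rho}$ and $|w|^2+|w_\rho|^2=2|A_1|^2+2|A_2|^2$. With $\varphi=2\rho$, equation \eqref{eq:w} is equivalent to
\begin{equation}\label{eq:env}
2\iu A_\tau+s(\partial_y^2-\tfrac14)W=|W|^2W,\qquad W=(A_1+\e^{\iu\varphi}\bar A_2,\ A_2+\e^{\iu\varphi}\bar A_1).
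\end{equation}
Averaging over $\varphi$ and dropping $sA/4$ gives
\begin{equation}\label{eq:nls}
2\iu S_\tau+sS_{yy}=(G|S|^2)S .
\end{equation}

\subsection{Hydrodynamic form}
For $S=\sqrt n\,\e^{\iu\vartheta}$, system \eqref{eq:nls} becomes
\begin{equation}\label{eq:mad}
n_\tau+(sn\vartheta_y)_y=0,\qquad 2\vartheta_\tau+s\vartheta_y^2+Gn=s(\sqrt n)_{yy}/\sqrt n .
\end{equation}
Given a level $\mu$ and a wave number $\xi$, we set
\begin{equation}\label{eq:scal}
\theta=\xi y,\quad \sigma=\xi\sqrt{2\mu s},\quad n=\mu(1+R),\quad U=-\sqrt{2s/\mu}\,\vartheta_y=-\sigma\vartheta_\theta/\mu .
\end{equation}
Then $\partial_\tau=-\frac\sigma2\partial_\sigma$, so that $\sigma=0$ corresponds to infinite time, and
\begin{equation}\label{eq:RU}
\begin{aligned}
&R_\sigma+((1+R)U)_\theta=0,\\
&U_\sigma-U/\sigma+(\tfrac12U^2+GR-Q)_\theta=0,\qquad Q=\frac{(\sigma\mu^{-1}\partial_\theta)^2\sqrt{1+R}}{2\sqrt{1+R}} .
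\end{aligned}
\end{equation}

\subsection{Compression at second order}
We first omit $Q$ and expand in an amplitude $d$:
\[
R=d\,M\,(1,-1)+d^2N\,(1,1)+\dots,\qquad U=d\,V\,(1,-1)+d^2Z\,(1,1)+\dots
\]
The first order gives $M_\sigma+V_\theta=0$ and $V_\sigma-V/\sigma=M_\theta$. For finitely many real coefficients $c_k$, $k>0$, a solution in terms of modified Bessel functions is
\begin{equation}\label{eq:first}
M=\sum_kc_k\,k\sigma K_1(k\sigma)\sin k\theta,\qquad V=-\sum_kc_k\,k\sigma K_0(k\sigma)\cos k\theta .
\end{equation}
The second order gives $N_\sigma+(Z+MV)_\theta=0$ and $Z_\sigma-Z/\sigma+(\frac12V^2+3N)_\theta=0$. Eliminating $Z$, we find
\begin{equation}\label{eq:second}
N_{\sigma\sigma}-N_\sigma/\sigma=(3N+\Pi)_{\theta\theta},\qquad \Pi=V^2-\tfrac12M^2 .
\end{equation}
Let $N(\sigma,\theta)$ be the solution that decays exponentially as $\sigma\to\infty$.

\begin{lemma}[Compression]\label{lem:comp}
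There are coefficients $c_k$, indexed by finitely many positive integers, such that $M_\theta(0,0)>0$ and $N(0,0)>0$.
\end{lemma}

\begin{proof}
Multiply the $\cos m\theta$ component of \eqref{eq:second} by $J_1(\sqrt3m\sigma)$ and integrate by parts. This gives $N_m(0)=-\frac m{\sqrt3}\int_0^\infty J_1(\sqrt3m\sigma)\Pi_m\,\d\sigma$. Hence $N(0,0)=\sum c_kc_l\,\Gamma(k,l)$, where $\Gamma=\Gamma_++\Gamma_-$ and
\[
\begin{aligned}
\Gamma_\pm(k,l)=-\frac{kl(k\pm l)}{4\sqrt3}\int_0^\infty&\sigma^2J_1\bigl(\sqrt3(k\pm l)\sigma\bigr)\\
&\times\bigl(2K_0(k\sigma)K_0(l\sigma)\pm K_1(k\sigma)K_1(l\sigma)\bigr)\,\d\sigma .
\end{aligned}
\]
The kernel $\Gamma$ is symmetric, homogeneous of degree zero, and holomorphic for $|\arg k|,|\arg l|<\pi/6$. For $z=\e^{\iu\alpha}$,
\[
\Gamma_-(z,\bar z)=\frac{\sin\alpha}{2\sqrt3}\int_0^\infty\sigma^2I_1(2\sqrt3\,\sigma\sin\alpha)\bigl(2|K_0(z\sigma)|^2-|K_1(z\sigma)|^2\bigr)\,\d\sigma .
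\]
Let $\alpha\uparrow\pi/6$. The integrand stays bounded on bounded intervals. For large $\sigma$ it is at least $c\,\sigma^{1/2}\exp(-2\sigma(\cos\alpha-\sqrt3\sin\alpha))$ with a uniform $c>0$. So $\Gamma_-(z,\bar z)\to+\infty$, while $\Gamma_+(z,\bar z)$ stays bounded. Fix $z$ with $\Gamma(z,\bar z)>0$.

Take a domain that is symmetric about $\R$, contains $1$ and $z$, and has compact closure in the sector. By the identity theorem, the evaluations at rational points span a dense subspace of the dual of its Bergman space. The kernel $\Gamma$ defines a bounded bilinear form on this dual. Approximating the evaluation at $z$, we obtain complex $c_k$, indexed by finitely many positive rationals, with $\sum c_k\bar c_l\Gamma(k,l)>0$.

Since $\Gamma$ is real and symmetric for real arguments, the real parts or the imaginary parts of the $c_k$ have the same property. By homogeneity we may take integer indices. A small perturbation and, if necessary, a change of sign give $M_\theta(0,0)=\sum kc_k>0$.
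\qed
\end{proof}

We fix these coefficients from now on.

\subsection{Nonlinear ripples}
For $\frac14\le\kappa\le\frac12$ we use the weighted Wiener algebra with the norm
\begin{equation}\label{eq:norm}
\|F\|_\kappa=\sum_{m\in\mathbb Z}\ \sup_{\sigma>0}\ \e^{\kappa|m|(1+\sigma)}|F_m(\sigma)|,\qquad F=\sum_mF_m(\sigma)\e^{\iu m\theta}.
\end{equation}

\begin{lemma}[Linear problem]\label{lem:K}
For sources $F$ of mean zero, the system
\[
R_\sigma+U_\theta=F^{(1)},\qquad U_\sigma-U/\sigma+GR_\theta=F^{(2)}
\]
has a real linear solution operator $\cK$, independent of $\kappa$, with $\|\cK\partial_\theta F\|_\kappa\le C\|F\|_\kappa$. If $F=0$ for $\sigma<\sigma_*\le1$, then also $\|\cK(F/\sigma)\|_\kappa\le C(1+|\log\sigma_*|)\|F\|_\kappa$.
\end{lemma}

\begin{proof}
Consider a mode $m>0$ and an eigenvalue $g\in\{3,-1\}$ of $G$; negative modes follow by conjugation. In the variable $r=m\sigma$ the system is
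\[
R'+\iu U=F^{(1)}/m,\qquad U'-U/r+\iu gR=F^{(2)}/m,
\]
and its homogeneous part does not depend on $m$.

For $g=3$, the propagator from $r'$ to $r\le r'$ is bounded, and we integrate from infinity. For $g=-1$, the solutions with $R=rK_1(r)$ and $R=rI_1(r)$ give an exponential dichotomy on $[1,\infty)$ with any rate less than $1$. We integrate the decaying part from $1$ and the growing part from infinity. In both cases the resulting operator is bounded on $\e^{-\kappa r}L^\infty(1,\infty)$. On $(0,1]$ we continue the solution from $r=1$. The propagator towards $0$ is bounded, since the singular term is damping in that direction.

Both estimates follow. In the second, the source is $F/r$, and the logarithm comes from $\int\d r/r$.
\qed
\end{proof}

Let $Q^*$ be obtained from $Q$ by replacing $\sigma\mu^{-1}\partial_\theta$ with the multiplier $\iu\sigma m\mu^{-1}\chi(\sigma m\mu^{-3/4})$, whose norm is at most $2\mu^{-1/4}$.

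\begin{proposition}[Compressing ripple]\label{prop:ripple}
There are $c_0>0$ and $\theta_0\in(0,1)$ such that the following holds for all small $\delta>0$ and all $\mu\ge\mu_*(\delta)$. For $|d|\le\delta$, system \eqref{eq:RU} with $Q^*$ in place of $Q$ has a real solution with $\|(R,U)\|_{1/2}\le C|d|$. Its derivatives in $d$ are bounded in this norm, uniformly in $\mu$. For $d=\delta$ and $\sigma=0$,
\begin{equation}\label{eq:gain}
R_1+R_2\ge4c_0\delta^2\ \text{ on }[-\theta_0,\theta_0],\qquad \pm(R_1-R_2)\ge c_0\delta\ \text{ at }\pm\theta_0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $X^1$ be the first-order term given by \eqref{eq:first}. For $X=(R,U)$ we solve
\begin{equation}\label{eq:fix}
X=d\,X^1+\cK\partial_\theta\Phi(X),\qquad \Phi(X)=\bigl(-RU,\ Q^*-\tfrac12U^2\bigr).
\end{equation}
On a ball of radius $C|d|$, the map $\Phi$ has Lipschitz constant $\cO(|d|+\mu^{-1/2})$. The contraction principle gives a solution that is analytic in $d$ on a disc independent of $\mu$. Expanding \eqref{eq:fix} yields
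\[
R=d\,M\,(1,-1)+d^2N\,(1,1)+\cO(|d|^3+\mu^{-1/2}).
\]
Since $M$ is odd in $\theta$, Lemma~\ref{lem:comp} gives \eqref{eq:gain}.
\qed
\end{proof}

We recover the phase by integrating from $\sigma=\infty$:
\begin{equation}\label{eq:E}
E=\sqrt{1+R}\;\e^{\iu\psi},\qquad 2\psi_\tau=\beta-\mu GR,\qquad \beta=\mu(Q^*-\tfrac12U^2).
\end{equation}
Then $\psi_\theta=-\mu U/\sigma$, because both sides have the same time derivative and vanish at $\sigma=\infty$. Hence $\sqrt\mu\,\e^{-3\iu\mu\tau/2}E$ solves \eqref{eq:nls} up to the difference $Q-Q^*$. This difference involves only modes with $\sigma|m|\ge\mu^{3/4}$. By \eqref{eq:norm}, it and its derivatives contain the factor $\exp(-\frac14\mu^{3/4})$. Note that $E=1$ for $d=0$.

\section{The iteration}\label{sec:iter}

\subsection{Scales}
Given $P\ge2$, we choose parameters in the following order. First, $\delta$ is a small absolute constant. Next, $\gamma\in(0,\frac1{20}]$ satisfies $(1+10\gamma)^P\le1+c_0\delta^2$. Finally, $\tau_0$ is large. Put
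\[
\tau_j=(1+10\gamma)^j\tau_0,\qquad I_j=[\tau_j,\tau_{j+1}],\qquad \rho_j=\e^{\tau_j},\qquad h_j=\rho_j^{-\gamma}.
\]
Step $j$ uses four increasing wave numbers,
\[
\Xi_j=\rho_j^{1/2}h_j^2,\qquad \Lambda_j=\rho_j^{1/2}h_j,\qquad \xi_j=\rho_j^{1/2}h_j^{-1},\qquad \ell_j^{-1}=\rho_j^{1/2}h_j^{-2}\le\Xi_{j+1}.
\]
They belong to the old solution, the cutoff of the ripple, the ripple itself, and the correction. The levels will satisfy $\mu_0=\tau_0^P$ and
\begin{equation}\label{eq:mu}
(1+c_0\delta^2)\mu_j\le\mu_{j+1}\le2\mu_j,\qquad\text{so that}\quad\tau_j^P\le\mu_j\le\tau_j^C .
\end{equation}
Constants never depend on $j$ or $\tau_0$. Within a step we often omit the index $j$. A function is \emph{negligible} if it and each of its derivatives are $\cO(\rho_j^{-L})$ for every $L$. Since $P\ge2$, the difference $Q-Q^*$ is negligible.

\subsection{Dominant terms and admissible solutions}
Let $f^\flat$ denote convolution in $y$ with $\Lambda\check\chi(\Lambda y)\chi(y)$, where $\check\chi$ is the inverse Fourier transform of $\chi$. In the maximum norm, for $l\le k$ and every $L$,
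\begin{equation}\label{eq:moll}
\|\partial^lf^\flat\|\le C\Lambda^l\|f\|,\qquad \|\partial^l(f-f^\flat)\|\le C\Lambda^{l-k}\|\partial^kf\|+C\Lambda^{-L}\|f\| .
\end{equation}
Suppose that we are given envelopes $A$ at time $\tau_j$, a centre $y_j$ and a level $\mu_j$. Put $B=A^\flat(\tau_j,\cdot)$ and
\[
Y=\Lambda(y-y_j),\qquad\theta=\xi(y-y_j),\qquad\sigma=\xi\sqrt{2\mu s}.
\]
The \emph{dominant term} on $I_j$ is
\begin{equation}\label{eq:S}
S=B(y)\,\exp\bigl(-\tfrac\iu2(\tau-\tau_j)G|B(y)|^2\bigr)\,E(\sigma,\theta)\big|_{d=\delta\chi(Y)} .
\end{equation}
On $I_j$, the variable $\sigma$ decreases from $\sqrt{2\mu}\,h^{-1}$ to $\sqrt{2\mu}\,h^4$. Thus the ripple is negligible at $\tau_j$ and almost fully developed at $\tau_{j+1}$.

We measure imbalance by $\Delta(A)=|\log(1+|A_1|^2)-\log(1+|A_2|^2)|$.

\begin{definition}
A solution of \eqref{eq:w} on $[\tau_0,\tau_j]\times\R$ is \emph{$(j,k)$-admissible} if its envelopes have the following properties.
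\begin{itemize}
\item[(A1)] $A$ is $C^k$ in $y$, with $|\partial_y^lA|\le\mu_j\Xi_j^l$ for $0\le l\le k$. Moreover, $A(\tau_0,y)=0$ for $|y|\ge r_j:=4(\tau_0+\dots+\tau_j)$.
\item[(A2)] At time $\tau_j$ we have $|A_1(y_j)|^2=|A_2(y_j)|^2=\mu_j$, and $\Delta(A)\le1+4\sum_{i<j}h_i^{1/2}$ for all $y$.
\item[(A3)] On $I_i$, $i<j$, we have $|A-S|+\sqrt s\,|\partial_y(A-S)|\le\sum_{i\le i'<j}h_{i'}^{1/2}$.
\end{itemize}
In (A3), $S$ is the dominant term formed at step $i$ from the admissible solution of that step. It is not changed afterwards.
\end{definition}

By (A1), (A2) and \eqref{eq:moll},
\begin{equation}\label{eq:flat}
|B_1|^2,\ |B_2|^2=\mu+\cO(h\tau^C)\qquad\text{for }|Y|\le4 .
\end{equation}

\subsection{Bounds for the dominant term}
Let $\cA$ be the class of smooth functions $b(\tau,Y,\theta,\varphi)$, $\tau\in I_j$, that are periodic in $\theta$, are trigonometric polynomials of bounded degree in $\varphi$, and satisfy
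\[
\sup_{Y,\varphi}\|\partial_\tau^l\partial_Y^{l'}b\|_\kappa\le C\tau_j^C\qquad\text{for all }l,l'\text{ and }\kappa<\tfrac12 .
\]
Here $C$ may depend on $l,l',\kappa$, and the supremum in \eqref{eq:norm} is taken over $I_j$. The class $\cA$ is an algebra. It is preserved by $(1+\sigma)\partial_\theta$, and hence by $\sqrt s\,\xi\partial_\theta$. It is also preserved by $\int_{\tau_j}^\tau$, because the weight in \eqref{eq:norm} decreases in time.

By Proposition~\ref{prop:ripple}, \eqref{eq:RU} and \eqref{eq:E}, the functions $B,R,U,\beta,\psi$ belong to $\cA$. Since $\sqrt s\,\Lambda\le h$, the derivative $\sqrt s\,\partial_y$ gains a factor $h$ when it acts through $Y$. Together with \eqref{eq:flat}, this gives the following properties. Their constants do not depend on $k$.
\begin{itemize}
\item[(S1)] Each derivative of $S$, $E$, $\beta$ with respect to $\partial_\tau$ and $\sqrt s\,\partial_y$ is $\cO(\tau^C)$. The defect of $S$ in \eqref{eq:nls} and its derivatives of this kind are $\cO(h\tau^C)$. Moreover, $\Delta(S)\le6$.
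\item[(S2)] For $|Y|\ge2$ we have $E=1$ and $\sqrt s\,S_y=\cO(h\tau^C)$, again with derivatives.
\item[(S3)] For $|Y|\le4$ we have $S=\sqrt n\,\e^{\iu\vartheta}$, where, with an absolute constant $C$,
\[
\Bigl|\frac n\mu-1\Bigr|+\frac{|n_\tau|+\sqrt s\,|n_y|}n+\sqrt s\,\Bigl|\Bigl(\frac{n_\tau}n\Bigr)_y\Bigr|+\frac{|s\vartheta_y|+|(s\vartheta_y)_\tau|}{\sqrt{s\mu}}\le C\delta .
\]
\end{itemize}

\section{Main results}\label{sec:main}

\subsection{Slowly decaying solutions}

\begin{theorem}[Failure of the linear decay rate]\label{thm:main}
Let $p>0$ and $-1<c<1$. There are solutions $u$ of \eqref{eq:KG} with Schwartz initial data and arbitrarily small energy such that
\[
|u(t,ct)|+|\partial_tu(t,ct)|\ge t^{-1/2}(\log t)^p\qquad\text{for all large }t
\]
and
\[
\limsup_{t\to\infty}\ t^{1/2}(\log t)^{-p}\,|u(t,ct)|=\infty .
\]
In particular, these solutions have no representation \eqref{eq:ms} with bounded envelopes, whatever real phase corrections are used.
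\end{theorem}

\subsection{The iteration step}

\begin{theorem}[Adding one ripple]\label{thm:step}
There are an absolute constant $C_0$, an integer $k_*$ and thresholds $\tau_*(k)$ with the following property. Let $k\ge k_*$, $\tau_0\ge\tau_*(k_*)$ and $\tau_j\ge\tau_*(k)$. If $A$ is $(j,k)$-admissible, then there is a $(j+1,k+1)$-admissible $A^+$ whose level satisfies \eqref{eq:mu}, whose centre satisfies $|y_{j+1}-y_j|\le1/\xi_j$, and for which
\begin{equation}\label{eq:incr}
|\partial_y^l(A^+-A)|\le\rho_j^{\,C_0+l-\gamma k/3}\qquad\text{on }[\tau_0,\tau_j]\times\R,\quad 0\le l\le k .
\end{equation}
\end{theorem}

Both theorems are proved at the end of Section~\ref{sec:stab}.

\section{Consistency}\label{sec:cons}

\begin{lemma}[Defect bound]\label{lem:defect}
Let $w$ be $(j,k)$-admissible, $k\ge3$, with $\tau_j$ large depending on $k$. Then $w^\flat$ extends to a function $\wt w$ on $[\tau_0,\tau_{j+1}]\times\R$ that is smooth in $y$, is $C^1$ and piecewise $C^2$ in $\tau$, and vanishes for $|y|\ge r_j+\tau_j+2$. This function and its envelopes $\wt A$ satisfy
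\begin{align}
|\wt A-S|+\sqrt s\,|\partial_y(\wt A-S)|&\le C\tau_j^Ch\qquad\text{on }I_j,\label{eq:close}\\
|\partial_y^l\wt A|+\sqrt s\,|\partial_y^{l+1}\wt A|&\le C\tau_j^C\xi^l,\label{eq:der}\\
|\partial_y^l\cN(\wt w)|&\le C\tau_j^C\xi^lh^{k/2}\label{eq:def}
\end{align}
for all $l\ge0$, where $C$ depends on $k$ and $l$.
\end{lemma}

\begin{proof}
(a) \emph{The past.} On $[\tau_0,\tau_j]$, the bound \eqref{eq:der} follows from (A1), (A3), (S1) and \eqref{eq:moll}. The defect is $|w^\flat|^2w^\flat-(|w|^2w)^\flat$. It is $\cO(\mu^3h^k)$, and its $l$-th derivative is $\cO(\mu^3\Lambda^l)$ for every $l$. Interpolation gives \eqref{eq:def}.

(b) \emph{Modulated Fourier expansion.} On $I_j$ we set
\[
\phi=\psi-\tfrac12(\tau-\tau_j)G|B|^2\in\cA
\]
and look for envelopes $\e^{\iu\phi}b(\tau,Y,\theta,\varphi)$ with $\varphi=2\rho-\phi_1-\phi_2$. With this choice of $\varphi$, the factor $\e^{\iu\phi}$ cancels from \eqref{eq:env}. What remains is the same equation for $b$, with the substitutions
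\[
\begin{aligned}
\partial_\tau&\to\partial_\tau+\iu\phi_\tau+\bigl(2\rho-(\phi_1+\phi_2)_\tau\bigr)\partial_\varphi,\\
\partial_y&\to\Lambda\partial_Y+\xi\partial_\theta+\iu\phi_y-(\phi_1+\phi_2)_y\,\partial_\varphi,
\end{aligned}
\]
where $\phi_y=(\Lambda\partial_Y+\xi\partial_\theta)\phi$. Every term except $4\iu\rho\,b_\varphi$ maps $\cA$ to $\cA$. Every term that contains $\partial_Y$ gains a factor $h$.

We claim that for each $i\ge1$ there is $b\in b^0+h\cA$, where $b^0=B\sqrt{1+R}$, with three properties modulo negligible functions:
\begin{itemize}
\item the $\varphi$-mean of the defect lies in $h^i\cA$;
\item the oscillating part of the defect lies in $h^{i-1}\cA$;
\item the mismatch $b(\tau_j,Y,\theta,2\rho_j)-B$ is $\cO(h^i\tau_j^C)$, with all its $Y$-derivatives.
\end{itemize}
All terms will be independent of $\theta$ for $|Y|\ge2$ and will vanish outside the support of $B$. For $i=1$ the function $b^0$ has these properties, by \eqref{eq:flat} and \eqref{eq:E}.

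To pass from $i$ to $i+1$, first remove the oscillating part $g$ of the defect by adding $-(4\iu\rho)^{-1}\partial_\varphi^{-1}g$. Since $\rho^{-1}\in h^2\cA$, all other effects of this term are of order $h^{i+1}$.

Next add a term $b'\in h^i\cA$ that is independent of $\varphi$. Up to order $h^{i+1}$, it changes the mean defect by the linearization of \eqref{eq:nls} about \eqref{eq:S} at fixed $Y$. It therefore suffices to solve this linearized system, with relative error in $h\cA$, for a source in $\cA$ and a prescribed $\theta$-mean at $\tau_j$. The other $\theta$-modes are negligible at $\tau_j$ by \eqref{eq:norm}. We split the source and the initial value by means of $\chi(Y/2)$ and treat the two parts separately.

(c) \emph{Linearized system for $|Y|\ge2$.} Here nothing depends on $\theta$, and the system is
\[
2\iu b'_\tau=(G\nu)B+g,\qquad\nu=2\re(\bar Bb').
\]
It implies $\nu_\tau=\im(\bar Bg)$, so two integrations in $\tau$ solve it in $\cA$.

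(d) \emph{Linearized system for $|Y|\le4$.} Write $b'=b^0(r+\iu q)$. By \eqref{eq:flat} we may replace $|B|^2$ by $\mu$, and we may replace $Q$ by $Q^*$. We obtain the linearization of \eqref{eq:mad} with a source in $\cA$. For
\[
X'=(R',U')=\bigl(2(1+R)r,\ -\sigma q_\theta/\mu\bigr),
\]
this is the linearization of \eqref{eq:RU} with a source $g/\sigma$, $g\in\cA$.

The $\theta$-mean of $U'$ is zero. That of $R'$ is found by integration from its initial value. Extending all sources by zero outside $I_j$, we determine the other modes from
\[
X'-\text{mean}\,X'=\cK\bigl((g-\text{mean}\,g)/\sigma\bigr)+\cK\partial_\theta\bigl(\Phi'(X)X'\bigr).
\]
As in \eqref{eq:fix}, the last operator is a contraction for all $\kappa\in[\frac14,\frac12]$. Lemma~\ref{lem:K} then bounds $X'$ with a loss of $C\tau_j$. Derivatives in $Y$ are bounded by differentiating this equation, and derivatives in $\tau$ by using the differential equation. So $X'\in\cA$.

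Finally, $q\in\cA$ is obtained by integrating the linearized phase equation from $\tau_j$, with the prescribed mean and with $q_\theta=-\mu U'/\sigma$ initially. This relation persists because both sides have the same time derivative. The claim follows.

(e) \emph{Conclusion.} Take $i=k+\lceil C/\gamma\rceil$ and form $w_A$ with $A=\e^{\iu\phi}b$. The defect of $w_A$ in \eqref{eq:w} is a combination of the defect in \eqref{eq:env} and its first time derivative, which costs a fixed power of $\rho$. The remaining mismatch of the Cauchy data at $\tau_j$ is removed by adding a function that is affine in $\rho$, again at the cost of a fixed power of $\rho$. This defines $\wt w$, and \eqref{eq:close}--\eqref{eq:def} follow from the definition of $\cA$.
\qed
\end{proof}

\section{Stability}\label{sec:stab}

\subsection{Linear stability}
In this section $\|\cdot\|$ is the $L^2$ norm in $y$, and
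\[
\|f\|_{\pm1}=\|(1-s\partial_y^2)^{\pm1/2}f\|.
\]
We put $T=\tau_{j+1}$ and write $\mathcal H_{\pm1}$ for the Hilbert spaces with squared norms $\int_{\tau_0}^T\|f\|_{\pm1}^2\,\d\tau$. The linearization of $\cN$ at $\wt w$ is
\[
\mathcal Lv=\rho(v_{\rho\rho}+v)-s(v_{yy}-\tfrac14v)+2|\wt w|^2v+\wt w^2\bar v .
\]
It is symmetric with respect to $\re\iint f\bar g\,\d y\,\d\tau$.

\begin{lemma}[A priori estimate]\label{lem:lin}
If $\delta$ is small, $\tau_0$ is large, and $\tau_j$ is large depending on $k$, then
\[
\|v\|_{\mathcal H_1}\le T^C\|\mathcal Lv\|_{\mathcal H_1}\qquad\text{for all }v\in C_c^\infty((\tau_0,T)\times\R),
\]
with $C$ independent of $j$ and $k$. Consequently, $\mathcal L$ has a linear right inverse on $\mathcal H_{-1}$ of norm at most $T^C$.
\end{lemma}

\begin{proof}
The second statement follows from the first by symmetry and the Riesz representation theorem.

(a) \emph{Remainders.} Let $f=\mathcal Lv$ and $\dot v=v_\rho$, and let $a$ be the envelopes of $v$. We identify $\mathbb C$ with $\R^2$ and define the symmetric matrix $\cV$ by $\cV v=2|w_S|^2v+w_S^2\bar v$. Put
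\[
K=\tfrac12s\bigl(\|\dot v_y\|^2+\|v_y\|^2\bigr)+\tfrac12s^3\|v_{yy}\|^2=s\|a_y\|^2+\tfrac12s^3\|v_{yy}\|^2
\]
and $\|a\|_*^2=K+\|a\|^2$. By (A3), \eqref{eq:moll} and \eqref{eq:close},
\begin{equation}\label{eq:flow}
v_\tau=\rho\dot v,\qquad \dot v_\tau=-\rho v+sv_{yy}-\cV v+\tilde f,\qquad \|\tilde f-f\|_1\le\tau^C\rho^{-\gamma/3}\|a\|_* .
\end{equation}
Direct differentiation gives
\begin{equation}\label{eq:K}
K_\tau=-s\|a_y\|^2-\tfrac32s^3\|v_{yy}\|^2+s\int\dot v_y\cdot(\tilde f-\cV v)_y\,\d y .
\end{equation}
We call a quantity a \emph{remainder} if it is bounded by a constant times
\[
\Omega=\int_{\tau_0}^T\bigl(\rho^{-\gamma/4}\|a\|_*^2+\tau^C\|f\|_1\|a\|_*+\|f\|_1^2\bigr)\,\d\tau .
\]
The contributions of $\tilde f$ below are remainders. Since $|\partial_\tau\|a\|_*^2|\le\tau^C(\|a\|_*^2+\|f\|_1^2)$, the sum $\sum_i\tau_i^C\rho_i^{-\gamma/3}\|a(\tau_i)\|_*^2$ is a remainder as well.

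(b) \emph{Averaging.} Let $\cP(a)$ be a pointwise quadratic form whose coefficients obey the derivative bounds in (S1), and differentiate $K+\int\cP(a)\,\d y$ along \eqref{eq:flow}. Apart from the forcing and the term $-\frac32s^3\|v_{yy}\|^2$, one integration by parts gives the integral of a quadratic form in $(a,\sqrt s\,a_y)$. Its coefficients are trigonometric polynomials in $2\rho$. Its mean over $\rho$ is the derivative of $s\|a_y\|^2+\int\cP(a)\,\d y$ along
\begin{equation}\label{eq:linnls}
2\iu a_\tau+sa_{yy}=(G|S|^2)a+(G\nu)S,\qquad\nu=2\re(\bar Sa).
\end{equation}

Oscillating terms that contain at most one factor $\sqrt s\,a_y$ integrate to remainders. To see this, integrate by parts in time on each $I_i$, which gains $\rho^{-1}$. Move any $y$-derivative off $a_\tau$, and use
\[
\|a_\tau\|\le C\bigl(s\|v_{yy}\|+\tau^C\|a\|+\|\tilde f\|\bigr)\le C\rho^{1/2}\|a\|_*+C\|\tilde f\| .
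\]
The boundary terms are covered by (a).

(c) \emph{The multiplier.} Let $g$ be smooth with $1\le g\le2$ on $[0,2]$ and $g(x)=x$ for $x\ge2$. With $n=|S|^2$, a small absolute constant $\eta>0$, and summation over both components, we choose
\[
\cP(a)=\tfrac12\nu\,G\nu+\beta|a|^2+\frac{R_\tau}{1+R}\,\nu\,q+\eta\,q\,G\nu,\qquad q=\frac{\im(\bar Sa)}{g(n)} .
\]
Here $R$ and $\beta$ belong to the ripple of the current interval $I_i$. They vanish for $|Y|\ge2$. As forms in $a$, the last two terms have coefficients $\cO(\delta)$ and $\cO(\eta)$, by the bound on $\Delta(S)$.

The coefficients of $\cP$ jump by $\cO(\tau_i^C\rho_i^{-\gamma/3})$ at $\tau_i$. For $S$ this follows from (A3) and \eqref{eq:moll}. For $\beta$ and $R_\tau$, note that they are negligible at the start of each interval and $\cO(\tau^C\sigma)$ at its end. Thus the jumps of $K+\int\cP\,\d y$ sum to a remainder.

Put $D=\partial_y-E_y/E$ and $H=(n/g(n))^{1/2}G\nu$. We claim that the mean derivative from (b) is at most
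\begin{equation}\label{eq:mean}
-(1-C\delta-C\eta)\,s\|Da\|^2-(\tfrac12\eta-C\delta)\|H\|^2+\tau^C\rho^{-\gamma/3}\|a\|_*^2,
\end{equation}
where the constants multiplying $\delta$ and $\eta$ are absolute.

Take smooth cutoffs with $\zeta_1(Y)^2+\zeta_2(Y)^2=1$, supported in $|Y|\ge2$ and $|Y|\le4$, respectively. The mean derivative is a form in $(a,\sqrt s\,a_y)$. Replacing it by the sum of its values at $\zeta_1a$ and $\zeta_2a$ therefore affects only the last term in \eqref{eq:mean}. The $\cO(h\tau^C)$ errors in (S1) and (S2) also contribute only to that term, and we omit them in (d) and (e).

(d) \emph{Away from the ripple.} For $|Y|\ge2$ we may treat $S$ as a solution of \eqref{eq:nls} that is constant in $y$. Then \eqref{eq:linnls} gives
\[
\nu_\tau=-s\im(\bar Sa_{yy}),\qquad 2g(n)\,q_\tau=s\re(\bar Sa_{yy})-n\,G\nu,
\]
and the derivative of $\int(s|a_y|^2+\frac12\nu\,G\nu)\,\d y$ equals $-s\|a_y\|^2$. Since $\Delta(S)\le6$, the derivative of $\int q\,G\nu\,\d y$ is at most $-\frac12\|H\|^2+Cs\|a_y\|^2$. This gives \eqref{eq:mean}.

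(e) \emph{Near the ripple.} For $|Y|\le4$ we have $a=S(r+\iu q)$, $\nu=2nr$ and $H=G\nu$. System \eqref{eq:linnls} reads
\begin{equation}\label{eq:nuq}
\nu_\tau+s(\vartheta_y\nu+nq_y)_y=0,\qquad 2q_\tau+2s\vartheta_yq_y+G\nu=s(nr_y)_y/n .
\end{equation}
Put $K_D=\int sn(r_y^2+q_y^2)\,\d y$, which equals $s\|Da\|^2$ up to the omitted errors. Integration by parts and \eqref{eq:mad}, together with $\beta=2\vartheta_\tau+Gn$, show that
\[
\begin{aligned}
\mathcal E&:=\int\Bigl(s|a_y|^2+\tfrac12\nu\,G\nu+\beta|a|^2+\frac{n_\tau}n\,\nu q\Bigr)\d y\\
&\phantom{:}=K_D+\int\bigl(2s\vartheta_y\nu q_y+\tfrac12\nu\,G\nu\bigr)\d y .
\end{aligned}
\]
System \eqref{eq:nuq} has the Hamiltonian form $2\nu_\tau=\mathcal E'_q$, $2q_\tau=-\mathcal E'_\nu$, where the primes denote variational derivatives. So only the coefficients in the last expression are differentiated:
\[
\begin{aligned}
\mathcal E_\tau&=-K_D+\int\Bigl(sn_\tau(r_y^2+q_y^2)-2snr_y\bigl(r\,n_\tau/n\bigr)_y+2(s\vartheta_y)_\tau\,\nu q_y\Bigr)\d y\\
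&\le-(1-C\delta)K_D+C\delta\|\nu\|^2,
\end{aligned}
\]
by (S3). Likewise, \eqref{eq:nuq} and (S3) give
\[
\begin{aligned}
\partial_\tau\!\int q\,G\nu\,\d y&=-\tfrac12\|G\nu\|^2+s\int\Bigl(q_y\,G(\vartheta_y\nu+nq_y)-\vartheta_yq_y\,G\nu\\
&\hspace{3.6cm}-\tfrac12nr_y\bigl((G\nu)/n\bigr)_y\Bigr)\d y\\
&\le-\tfrac12\|G\nu\|^2+CK_D+C\delta\|\nu\|^2 .
\end{aligned}
\]
Since $\|\nu\|\le\|G\nu\|$, this proves \eqref{eq:mean}. Only the invertibility of $G$ is used here, not a sign condition.

(f) \emph{Oscillating terms with two derivatives.} These terms are not covered by (b), and individually they have size $\mu K$. We show that their leading parts cancel.

Write $\cP=\frac12\mathcal B\dot v\cdot\dot v+\mathcal Cv\cdot\dot v+\frac12\mathcal Dv\cdot v$, and let a prime now denote the derivative in the fast variable $\rho$ alone. Since $\cP$ is constant under this derivative at fixed $a$, the symmetric part of $\mathcal C$ is $-\frac12\mathcal B'$. By \eqref{eq:flow} and \eqref{eq:K}, the terms with two derivatives, other than $-s|a_y|^2$, are
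\[
-s(\mathcal B+\cV)\dot v_y\cdot v_y+\tfrac12s\,\mathcal B'v_y\cdot v_y .
\]
Add $\frac12s^2\int(\mathcal B+\cV)v_y\cdot v_y\,\d y$ to the multiplier. Its jumps and its slow time derivative give remainders. Its fast derivative has mean zero and turns the displayed expression into
\[
s\,(\mathcal B+\tfrac12\cV)'v_y\cdot v_y .
\]

To evaluate this, let $z_1=S_1\e^{-\iu\rho}$ and $z_2=\bar S_2\e^{\iu\rho}$. At $v=0$ we have $\nu_1=-\im(\bar z_1\dot v)$ and $\nu_2=\im(\bar z_2\dot v)$. The oscillating part of $\frac12\nu\,G\nu$ is therefore
\[
-\tfrac14\re\bigl((\bar z_1^2+\bar z_2^2)\dot v^2\bigr)-\re(\bar z_1z_2)\,|\dot v|^2,
\]
which is also the oscillating part of $-\frac14\cV\dot v\cdot\dot v$. The term $\beta|a|^2$ does not contribute to $\mathcal B'$. Hence $(\mathcal B+\frac12\cV)'=\cO(\delta+\eta)$.

In the oscillating part of what is left, we replace $a_y$ by $Da$. The difference oscillates and contains at most one derivative, so it is covered by (b). The result is bounded by $C(\delta+\eta)s\|Da\|^2$.

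(g) \emph{Conclusion.} Fix $\eta$ small, and then $\delta$ much smaller than $\eta$. The multiplier vanishes at $\tau_0$ and at $T$. Steps (b)--(f) thus give
\begin{equation}\label{eq:J}
J:=\int_{\tau_0}^T\bigl(s\|Da\|^2+s^3\|v_{yy}\|^2+\|H\|^2\bigr)\,\d\tau\le C\Omega .
\end{equation}
It remains to control $\|a\|$. By \eqref{eq:flow},
\[
\partial_\tau\bigl(\|a\|^2+\tfrac12s^2\|v_y\|^2\bigr)\le\int\dot v\cdot(\tilde f-\cV v)\,\d y .
\]
The mean of $-\dot v\cdot\cV v$ is $\im(\bar aS)\,G\nu$, which is bounded by $\tau^C|a||H|$. The oscillating part is treated as in (b). With $F=\|f\|_{\mathcal H_1}^2$ and $\Theta=\int\rho^{-\gamma/4}\|a\|_*^2\,\d\tau$, we obtain
\[
\|a(\tau)\|^2\le\tau^C(J+F+\Theta).
\]
Moreover, $s\|a_y\|^2\le2s\|Da\|^2+\tau^C\|a\|^2$. For large $\tau_0$ these bounds give $\Theta\le\rho_0^{-\gamma/5}(J+F)$ and $\int\|a\|_*^2\,\d\tau\le T^C(J+F)$. Now \eqref{eq:J} and Young's inequality yield $J\le T^CF$, which proves the lemma.
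\qed
\end{proof}

\subsection{Nonlinear stability}

\begin{lemma}[Removal of the defect]\label{lem:nonlin}
Let $k$ be large, and let $\tau_j$ be large depending on $k$. There is a solution $w^+$ of \eqref{eq:w} on $[\tau_0,\tau_{j+1}]\times\R$ whose data at $\tau_0$ vanish for $|y|\ge r_{j+1}$ and whose envelopes satisfy
\[
|\partial_y^l(A^+-\wt A)|\le\rho_j^{\,C_1-\gamma k/3}\,\ell^{-l},\qquad 0\le l\le k+1,
\]
with an absolute constant $C_1$.
\end{lemma}

\begin{proof}
(a) \emph{Higher derivatives.} Let $\mathcal M=(1-\ell^2\partial_y^2)^{k+4}$. It commutes with $\mathcal L$, except for the potential. Since $\ell\xi=h$, the Leibniz rule and \eqref{eq:der} show that $\mathcal M\mathcal L\mathcal M^{-1}-\mathcal L$ has norm $\cO(h\tau_j^C)$ on $\mathcal H_{-1}$. By Lemma~\ref{lem:lin} and a Neumann series, $\mathcal M\mathcal L\mathcal M^{-1}$ has a right inverse of norm at most $2T^C$.

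Let $H^m$ denote the Sobolev space defined with $\ell\partial_y$, and put $m=2k+7$. Up to a fixed power of $\rho_j$, the norm $\|\mathcal Mf\|_{-1}$ is equivalent to the $H^m$ norm. So $\mathcal L$ has a right inverse $\mathcal R$ on $L^2H^m$. The equation bounds $v_{\rho\rho}$ in $L^2H^{m-2}$ for $v=\mathcal Rf$, and hence
\[
\|v\|_{L^2H^m}+\|(v,v_\rho)\|_{L^\infty H^{m-2}}\le\rho_j^C\|f\|_{L^2H^m}.
\]
Here and below, the exponent in $\rho_j^C$ is absolute. Constants and powers of $\tau_j$ that depend on $k$ are absorbed by taking $\tau_j$ large.

(b) \emph{Contraction.} We solve $\cN(\wt w+\mathcal Rf)=0$ in the form
\[
f=-\cN(\wt w)-\bigl(2\wt w|v|^2+\overline{\wt w}\,v^2+|v|^2v\bigr),\qquad v=\mathcal Rf .
\]
By \eqref{eq:def}, the norm of $\cN(\wt w)$ in $L^2H^m$ is at most $\rho_j^{-\gamma k/3}$. On the ball of twice this radius, the right-hand side has Lipschitz constant at most $\rho_j^{C-\gamma k/3}$. This follows from \eqref{eq:der} and the inequality $\|fg\|_{H^m}\le C(\|f\|_\infty\|g\|_{H^m}+\|g\|_\infty\|f\|_{H^m})$. For large $k$ we thus obtain an exact solution $\wt w+v$ with the stated bounds.

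(c) \emph{Support.} Multiply the Cauchy data of $v$ at $\tau_0$ by a smooth cutoff that equals $1$ for $|y|\le r_j+3T$ and vanishes for $|y|\ge r_j+4T=r_{j+1}$. Let $w^+$ be the solution with the modified data. By finite speed of propagation, $w^+=\wt w+v$ for $|y|\le r_j+2T$.

Elsewhere $\wt w=0$, and $w^+$ depends only on the data in $|y|\ge r_j+T$. These data are $\cO(\rho_j^{C-\gamma k/3})$ in $H^{m-2}$. The linear part of \eqref{eq:w} does not increase $\|w_\rho\|^2+\|w\|^2+s^2\|w_y\|^2+\frac14s^2\|w\|^2$. So the usual energy estimate for small solutions preserves the bound in $H^{m-3}$ up to time $T$.
\qed
\end{proof}

\medskip\noindent
{\it Proof of Theorem~\ref{thm:step}.}
Take $w^+$ from Lemma~\ref{lem:nonlin}. The bound \eqref{eq:incr} follows from that lemma and \eqref{eq:moll}. Together with \eqref{eq:close}, it gives (A3) for large $k$.

At time $\tau_{j+1}$ we have $\sigma=\sqrt{2\mu}\,h^4$, and $R_\sigma$ is bounded. For $|\theta|\le\theta_0$, the densities $|A_1^+|^2$ and $|A_2^+|^2$ therefore equal the components of $\mu_j(1+R(0,\theta))$, with $d=\delta$, up to an error $o(1)$. By \eqref{eq:gain} they coincide at some point of this interval. We take that point as $y_{j+1}$ and the common value as $\mu_{j+1}$. Then \eqref{eq:gain} gives \eqref{eq:mu}.

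For $|Y|\le2$ we have $\Delta(A^+(\tau_{j+1}))\le C\delta\le1$. For $|Y|\ge2$, the moduli of the components of $A^+$ on $I_j$ differ from those of $A(\tau_j)$ by at most $2h^{1/2}$. This proves (A2). It also proves the case $l=0$ of (A1), because $\mu_{j+1}\ge\mu_j+1$. The cases $1\le l\le k+1$ follow from \eqref{eq:der} and Lemma~\ref{lem:nonlin}, since $\xi/h=\ell^{-1}\le\Xi_{j+1}$.
\qed

\medskip\noindent
{\it Proof of Theorem~\ref{thm:main}.}
(a) \emph{The limit.} Take $P=2p+2$, a large $k_0$, and then a large $\tau_0$. The data $A_1=A_2=\sqrt{\mu_0}\,\chi(\Xi_0y)$ with $y_0=0$ are $(0,k_0)$-admissible. Choose $k_j\to\infty$ with $k_j\le k_{j+1}\le k_j+1$ and $\tau_j\ge\tau_*(k_j)$, and apply Theorem~\ref{thm:step} repeatedly.

The $j$-th increment of the data at $\tau_0$ satisfies \eqref{eq:incr} and is supported where $\e^{|y|}\le\e^{r_{j+1}}\le\rho_j^C$. Hence the data converge to a smooth limit, and each derivative converges in the maximum norm with any weight $\e^{L|y|}$. By \eqref{eq:incr}, the solutions converge to a solution $w$ of \eqref{eq:w} for $\tau\ge\tau_0$. By (A3), on every $I_j$,
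\begin{equation}\label{eq:final}
|A-S|+\sqrt s\,|\partial_y(A-S)|\le2h_j^{1/2}.
\end{equation}
The centres converge to a point $y_*$ with $|y_*-y_j|\le2/\xi_j$. Since \eqref{eq:w} is invariant under translations in $y$, we may arrange that $\tanh y_*=c$.

(b) \emph{The lower bounds.} By (S3), both components of $|S(\tau,y_*)|^2$ are at least $\mu_j/2$ on $I_j$. By \eqref{eq:final} and \eqref{eq:mu},
\[
|w|^2+|w_\rho|^2\ge\mu_j\ge(\tfrac23\tau)^P\qquad\text{at }y=y_* .
\]
We have $\partial_tu=\rho^{-1/2}\bigl((w_\rho-\tfrac12sw)\cosh y-sw_y\sinh y\bigr)$, and $sw$ and $sw_y$ tend to zero by \eqref{eq:final} and (S1). Since $t=\rho\cosh y_*$, the first bound of the theorem follows.

Over a period in $\rho$ within $I_j$, the mean of $|w_S|^2$ at $y_*$ is $|S_1|^2+|S_2|^2+o(1)$. This gives the second bound.

(c) \emph{The data at $t=0$.} Each iterate has compactly supported data on the hyperbola $\rho=\rho_0$. It therefore defines a global solution of \eqref{eq:KG}, which we estimate in the region $0\le t\le(\rho_0^2+x^2)^{1/2}$.

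By the energy identity, the energy at time $t$ in the part $t+|x|\ge r$ of this region is at most the flux through the part $\rho_0\e^{|y|}\ge r$ of the hyperbola. By (a), this flux is $\cO(r^{-L})$ for every $L$, uniformly along the sequence. Thus $|u|\le C_L(1+t+|x|)^{-L}$ in the region, and the potential $|u|^2$ is integrable in time there.

Apply the same energy inequality to the differentiated equations. Gronwall's lemma and induction on the order give the same decay for every derivative, uniformly for all sufficiently late iterates. A subsequence of the data at $t=0$ thus converges to Schwartz data. By continuous dependence, the corresponding solution equals $\rho^{-1/2}w$ for $\rho\ge\rho_0$.

The energy of this solution is the flux through the hyperbola, which is at most
\[
C\int\e^{|y|}\bigl(|w|^2+|w_\rho|^2+s^2|w_y|^2+s|w|^4\bigr)\,\d y\qquad\text{at }\tau=\tau_0 .
\]
The starting data contribute $\cO(\mu_0/\Xi_0)$. For large $k_0$, the increments contribute $\cO(1/\rho_0)$. Both tend to zero as $\tau_0\to\infty$.
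\qed

\end{document}
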